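\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newcommand{\M}{\mathcal{M}}
\newcommand{\K}{\mathcal{K}}
\newcommand{\dc}{\mathcal{O}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Ec}{\mathcal{E}}
\newcommand{\Hil}{\mathcal{H}}
\newcommand{\Ax}{\mathfrak{A}}
\newcommand{\Zut}{\mathcal{Z}^1_t(\mathscr{A}_\K)}
\newcommand{\Rep}{\mathrm{Rep}}
\newcommand{\Ad}{\mathrm{Ad}\,}
\newcommand{\eps}{\varepsilon}
\newcommand{\si}{\sigma}
\newcommand{\la}{\lambda}
\newcommand{\ga}{\gamma}

\theoremstyle{plain}
\newtheorem{teo}{Theorem}[section]
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lemma}[teo]{Lemma}
\theoremstyle{definition}
\newtheorem{oss}[teo]{Remark}

\title{Infinite statistics and locally compact gauge groups\\
in globally hyperbolic spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

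\begin{document}
\maketitle

\begin{abstract}
The Doplicher--Roberts theorem describes the sectors with finite
statistics by a compact gauge group. We determine the whole category of
sharply localized sectors, with no restriction on the statistics, on any
globally hyperbolic spacetime of dimension $\geq 3$. The net is assumed
to satisfy punctured Haag duality, strong additivity and the split
property, the latter also in a form that takes charges into account.
We prove that the category is equivalent to that of all separable unitary
representations of an amenable locally compact group, and that the
observables are the fixed points of a net of Bose and Fermi fields.
Conjugates, covariance and a spectrum condition are not assumed.
The main step is the construction of an action of the free group on the
charges, whose nonamenability forces the existence of a classical
reference frame. Noncompact groups do occur.
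\end{abstract}

\tableofcontents

\section{Introduction}

A basic claim of algebraic quantum field theory is that the local
observables determine the charged fields and the gauge group. Doplicher,
Haag and Roberts showed that the sharply localized sectors of a net on
Minkowski space form a symmetric tensor $\mathrm{C}^*$-category, and that
an irreducible sector obeys para-Bose, para-Fermi or \emph{infinite}
statistics \cite{DHR}. Doplicher and Roberts proved that the sectors of the
first two kinds are the representations of a compact group acting on a net
of Bose and Fermi fields \cite{DR1,DR2}. The third kind is left out of this
theory. It is excluded for massive particles \cite{Fre1}, but it occurs in
conformal theories on the circle \cite{Fre2,Car}. One would like to know
whether, in higher dimensions, infinite statistics is a new form of
statistics or is again that of bosons and fermions with a hidden index.

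The question cannot be avoided in curved spacetimes, where there is no mass
gap to appeal to. The theory of sectors on a globally hyperbolic spacetime
$\M$ was begun in \cite{GLRV}. Ruzzi \cite{Ruz} proved that the category
$\Zut$ of path-independent 1-cocycles of the poset $\K$ of diamonds has a
tensor product and a symmetry whenever $\dim\M\geq3$, and that its objects
with finite statistics have conjugates. He left open the reconstruction of
the fields and of the gauge group. Later work has treated general
covariance, topological sectors and further structure of the category
\cite{BR1,BR2,Vas,BCS,CRV}. Whenever a gauge group is reconstructed there,
it is a compact group obtained from the objects with finite statistics.

We solve the reconstruction problem for the whole of $\Zut$, under four
assumptions stated in Section \ref{Ass}. The first is the punctured Haag
duality of \cite{Ruz}, for a net of infinite factors. The next two, strong
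additivity and the split property, are familiar from \cite{KLM}. The fourth
is the split property of the charged fields, expressed in terms of
observables. Given a locally compact group $G$ and a central element $k$
with $k^2=1$, let $\Rep(G,k)$ be the category of continuous unitary
representations of $G$ on nonzero separable Hilbert spaces. Its symmetry is
the flip, with a minus sign where both factors are odd under $k$.

\begin{teo}\label{main}
Let $\M$ be a globally hyperbolic spacetime of dimension $\geq3$, and let
$\mathscr{A}_\K$ satisfy (A1)--(A4). There are a second countable, amenable,
locally compact group $G$, a central $k\in G$ with $k^2=1$, and an
equivalence of symmetric tensor $\mathrm{C}^*$-categories
\[
 \Zut\;\simeq\;\Rep(G,k).
\]
The pair $(G,k)$ is unique up to isomorphism. The observables are the fixed
points of $G$ in an irreducible net of Bose and Fermi fields which
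implements all the sectors.
\end{teo}

Thus the sectors with infinite statistics are exactly the infinite
dimensional representations of the gauge group. In Appendix \ref{App} we
verify the assumptions in a model where $G$ is not compact.

The difficulty is to attach Hilbert spaces to the sectors. The proofs of the
Doplicher--Roberts theorem \cite{DR1,HM} rest on conjugates and on
integrality of the dimension, and neither is available here. Duality
theories for noncompact groups and for multiplicative unitaries
\cite{Tat,BaS,DPR,MR} have the Hilbert spaces, or a coherent system of
intertwiners that provides them, among their data. Our task is to derive
such a system from locality.

The idea is to make the net produce a classical reference frame for the
unknown group. In Section \ref{Free} we construct unitaries which fix a
vector, generate an action of the free group, and spread one diamond into a
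tree of mutually commuting copies. Sending a compensating charge to a
puncture gives almost invariant states on the algebra of this tree. Since
the free group is not amenable, suitable averages of charged operators over
distant vertices have a nonzero limit. Being an average over many commuting
copies, the limit is classical. This is an analogue of the Kesten--Stigum
phenomenon for branching processes \cite{KS}. In Section \ref{Loc} we show
that, relative to this frame, every sector is a direct sum of objects with
conjugates. The Doplicher--Roberts theorem then supplies the Hilbert spaces,
and the Mackey--Weil theorem shows that their symmetry group is locally
compact. The field net is constructed in Section \ref{Glob}.

\section{Sectors and absorption}

We recall what we need from \cite{Ruz}, state the assumptions, and draw a
first consequence of strong additivity.

\subsection{Preliminaries and assumptions}\label{Ass}

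\textbf{The net -} The spacetime $\M$ is connected, and $\K$ is its set of
diamonds \cite[Def.~3.3]{Ruz}. We write $\perp$ for causal disjointness,
$\dc_1\Subset\dc$ for $cl(\dc_1)\subset\dc$, and $\K_x$ for the set of
diamonds whose closure is causally disjoint from the point $x$. Let
$\dc\mapsto\A(\dc)$ be an isotonous, causal net of von Neumann algebras on a
separable Hilbert space $\Hil_o$. We assume:
\begin{itemize}
\item[(A1)] \emph{Punctured Haag duality.} Each $\A(\dc)$ is an infinite
factor. If $\dc\in\K_x$, then $\A(\dc)'$ is generated by the $\A(a)$ with
$a\in\K_x$, $a\perp\dc$.
\item[(A2)] \emph{Strong additivity.} If $\dc_1\Subset\dc$, then $\A(\dc)$
is generated by $\A(\dc_1)$ and the $\A(a)$ with $a\subset\dc$,
$a\perp\dc_1$.
\item[(A3)] \emph{Split property.} If $\dc_1\Subset\dc$, there is a type I
factor between $\A(\dc_1)$ and $\A(\dc)$.
\end{itemize}
Irreducibility, Haag duality and the Borchers property follow from (A1), so
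the results of \cite{Ruz} apply. Since $\A(\dc)$ and $\A(\dc)'$ are both
infinite, their normal functionals are vector functionals.

\medskip\noindent
\textbf{Cocycles and carriers -} For $z\in\Zut$, path-independence gives a
Hilbert space $\Hil_z$ and unitaries $V_a:\Hil_o\to\Hil_z$, $a\in\K$, with
$z(p)=V_{\partial_0p}^*V_{\partial_1p}$ for every path $p$. Causal
complements of diamonds are pathwise connected \cite[Prop.~3.6]{Ruz}, hence
\begin{equation}\label{loc}
V_a^*V_{a'}\in\A(\dc)\ \text{ if } a,a'\subseteq\dc,\qquad
V_a^*V_{a'}\in\A(\dc)'\ \text{ if } a,a'\perp\dc .
\end{equation}
We call a unitary $v:\Hil_o\to\Hil_z$ a \emph{carrier} of $z$. It is
\emph{localized in} $\dc$ if $V_\dc^*v\in\A(\dc)$, and \emph{localized
outside} $\dc$ if $V_a^*v\in\A(\dc)'$ for $a\perp\dc$.

\medskip\noindent
\textbf{Endomorphisms -} For $x\in\M$ put
$\Ax_x=\bigcup_{\dc\ni x}\A(\dc)'$. By (\ref{loc}),
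\[
 \pi_x(A)=V_aAV_a^*,\qquad A\in\A(\dc)',\quad x\in\dc,\quad a\subseteq\dc,
\]
defines a faithful representation of $\Ax_x$, normal on each $\A(\dc)'$.
Its restriction $\pi$ to $\A(a)$, $a\in\K_x$, does not depend on $x$, and
$\pi(A)v=vA$ for $A\in\A(a)$ and $v$ localized outside $a$.

If $v$ is localized outside a diamond containing $x$, then
$\rho_v=v^*\pi_x(\cdot)v$ is an endomorphism of $\Ax_x$, said to be
localized where $v$ is. For $v=V_a$ it extends the endomorphism $y^z(a)$ of
\cite[Sec.~4.2]{Ruz}, and we keep that notation. Let $\Delta_x$ be the
category of all the $\rho_v$, for all $z$, with their intertwiners. Its
tensor product is composition, so that $t\otimes1_\si=t$ and
$1_\si\otimes t=\si(t)$. By \cite[Sec.~4.2, 4.3]{Ruz}, in particular
Prop.~4.19,
\[
 z\mapsto y^z(a),\qquad t\mapsto t_a \qquad (a\in\K_x)
\]
is a symmetric tensor equivalence of $\Zut$ with $\Delta_x$. If $\si,\tau$
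are localized in $a$, then $\si(\A(a))\subseteq\A(a)$ and
$(\si,\tau)\subseteq\A(a)$. If they are localized in causally disjoint
diamonds, they commute and $\eps(\si,\tau)=1$. Our last assumption is:
\begin{itemize}
\item[(A4)] \emph{Split property for charges.} If $x\in\dc_1\Subset\dc$,
there is $\la\in\Delta_x$, localized outside $\dc_1$, such that
$\si\la=\la$ for every $\si\in\Delta_x$ localized outside $\dc$.
\end{itemize}
We say that $\la$ \emph{absorbs outside} $\dc$. Taking $\si$ inner gives
\begin{equation}\label{abs}
 \A(\dc)'\subseteq(\la,\la).
\end{equation}
The cocycle $r$ of $\la$ satisfies $z\otimes r\cong r$ for all $z$. It is
therefore independent of all choices, up to equivalence. We call the
endomorphisms in its class \emph{regular}. If $\mu$ is regular so is
$\si\mu$ for every $\si$, and $\mu$ is equivalent to an infinite multiple of
itself.

\begin{oss}
To understand (A4), suppose that the sectors are implemented by a split net
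of Bose fields with a compact gauge group. The fields outside $\dc$ lie in a
gauge invariant type I factor \cite{DL}. Writing its matrix units as
$\psi_i\psi_j^*$, for a multiplet of isometries $\psi_i$, one obtains
$\la=\sum_i\psi_i(\cdot)\psi_i^*$. Conversely, the field net that we
construct is split (Theorem \ref{field}e).
\end{oss}

\subsection{Nondegeneracy of the symmetry}

Closures of linear spans of operators are taken in the $\si$-weak topology.

\begin{lemma}\label{ND}
Let $\si\in\Delta_x$ and $\eps_\si=\eps(\si,\si)$.\\
(a) If $\si$ is localized in $\dc\in\K_x$, then $\A(\dc)$ is the closed span
of $\si(\A(\dc))\,\eps_\si\,\si(\A(\dc))$.\\
(b) If $\mu$ is regular, the identity of $\si\mu$ lies in the closed span of
the arrows $\si(S^*)\eps_\si\si(T)$ with $S,T\in(\mu,\si\mu)$.
\end{lemma}
\begin{proof}
(a) Conjugating by a unitary of $\A(\dc)$, we may assume that $\si$ is
localized in $a\Subset\dc$ and that $a'\perp a$ for some $a'\subset\dc$.
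Choose a unitary $u\in\A(\dc)$ with $\Ad u\circ\si$ localized in $a'$. Then
$\eps_\si=u^*\si(u)$. Suppose that $\langle\xi',\cdot\,\xi\rangle$ vanishes
on the span, and let $e,e'$ be the projections onto the closures of
$\si(\A(\dc))\xi$ and $\si(\A(\dc))\xi'$. Then $e'u^*e=0$, so $e$ is
orthogonal to $ue'u^*$.

Let $f$ be the projection onto the closed span of $\A(a)e\Hil_o$. It
commutes with $\A(a)$. Like $e$, it also commutes with the algebras of the
diamonds in $\dc$ causally disjoint from $a$. Hence $f\in\A(\dc)'$ by (A2).
Since $ue'u^*$ commutes with $\A(a)$, it is orthogonal to $f$. As $f$
commutes with $u$, we get $e'f=0$. So the functional vanishes on $\A(\dc)$.

(b) The claim depends only on the classes of $\si$ and $\mu$. Take $\si$ as
in (a), and $\mu$ absorbing outside a diamond causally disjoint from $\dc$.
Then $\A(\dc)\subseteq(\mu,\mu)=(\mu,\si\mu)$, and (a) applies.
\end{proof}

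\section{An action of the free group on the charges}\label{Free}

The aim of this section is to find a von Neumann algebra, containing a local
algebra, on which a regular endomorphism has a \emph{normal} left inverse.
All carriers are carriers of $r$.

\subsection{Construction of the action}

Fix a chart of a spacelike Cauchy surface whose domain is a Euclidean ball.
By a \emph{ball} we mean a diamond based on a relatively compact Euclidean
ball of this chart. Balls are \emph{separated} if their bases have disjoint
closures. We choose
\begin{itemize}
\item mutually separated balls $\tilde D$, $a_0$, $B_1$, and balls
$B_1\supset B_2\supset\cdots$ shrinking to a point $x\in\bigcap_n B_n$;
\item a ball $D\Subset\tilde D$, and mutually separated balls
$\dc_1^\pm,\dc_2^\pm,\tilde a\Subset D$;
\item mutually separated balls $a_1,a_2,a_3\Subset\tilde a$.
\end{itemize}
Let $x_i$ be the centre of $\dc_i^-$. A carrier localized outside $D$ is
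said to be localized in the \emph{exterior}.

\begin{lemma}\label{geo}
Let $R_1,\dots,R_4$ be taken from a family of mutually separated balls, to
which the exterior may be added if all these balls are $\Subset D$. Suppose
that $\{R_1,R_2\}\cap\{R_3,R_4\}=\emptyset$ and that $v_j$ is localized in
$R_j$. Then $v_1^*v_2$ commutes with $v_3^*v_4$.
\end{lemma}
\begin{proof}
We may assume that $R_1,R_2$ are balls. The Cauchy surface has dimension
$\geq2$, so their bases can be joined by an arc avoiding the closures of
$R_3$ and $R_4$. Then $v_1^*v_2$ is a product of elements of algebras
$\A(\dc)$, where $\dc$ is $R_1$, $R_2$ or a small ball along the arc. Both
$v_3$ and $v_4$ are localized outside each such $\dc$.
\end{proof}

\begin{prop}\label{ping}
There are a unit vector $\eta\in\Hil_o$ and unitaries $S_i\in\Ax_{x_i}$,
$C_i\in\A(\dc_i^-)$, $i=1,2$, with the following properties. Put
\[
 U_i=S_iC_i,\qquad \tilde U_i=\pi_{x_i}(S_i)\pi(C_i),\qquad
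 s_i\cdot v=\tilde U_i\,v\,U_i^* .
\]
(a) $U_i\eta=\eta$.\\
(b) If $v$ is localized outside $\dc_i^-$, then
$s_i\cdot v=\pi_{x_i}(S_i)vS_i^*$, and it is localized in $\dc_i^+$.\\
(c) If $v$ is localized outside $\dc_i^+$, then $s_i^{-1}\cdot v$ is
localized in $\dc_i^-$.
\end{prop}
\begin{proof}
(a) Let $\la_i\in\Delta_{x_i}$ absorb outside $\dc_i^-$, put
$\la_i^+=y^r(\dc_i^+)$, and choose a unitary $T_i\in(\la_i,\la_i^+)$. By
(\ref{abs}),
\[
 L_i:=T_i\A(\dc_i^-)'T_i^*\subseteq(\la_i^+,\la_i^+)\subseteq\A(\dc_i^+).
\]
Choose a unit vector $\zeta_i$ annihilated by infinite projections
$e_i\in\A(\dc_i^-)$ and $e_i'\in\A(\dc_i^-)'$. By (A3) the four algebras
$\A(\dc_i^\pm)$ lie in commuting type I factors, so any normal states on
them have a common normal extension to $\A(a_1)'$. Hence there is a vector
$\eta$ which, for $i=1,2$, induces the same state as $\zeta_i$ on
$\A(\dc_i^-)$ and the same state as $T_i\zeta_i$ on $L_i$.

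We now drop the index $i$. The map $A\zeta\mapsto A\eta$, $A\in\A(\dc^-)$,
defines a partial isometry in $\A(\dc^-)'$. Its initial and final
projections are orthogonal to the infinite projections $e'$ and $Te'T^*$
respectively. So it extends to a unitary $C'\in\A(\dc^-)'$ with
$C'\zeta=\eta$. In the same way, using $e$ and $T^*eT$, we find a unitary
$C\in\A(\dc^-)$ with $C\zeta=T^*\eta$. Put $S=TC'^*$. Then
$SC\eta=TC\zeta=\eta$. Moreover $S\in(\la,\la^+)$ and
$S\A(\dc^-)'S^*=L$.

(b) The formula holds because $\pi(C)v=vC$. Now
$V_{\dc^+}^*v\in(\rho_v,\la^+)\subseteq(\rho_v\la,\la^+\la)
=(\la,\la^+\la)$. Therefore
\[
 V_{\dc^+}^*(s\cdot v)=\la^+(S)\,V_{\dc^+}^*v\,S^*
 \in(\la^+,\la^+\la^+)\subseteq\A(\dc^+).
\]

(c) Take a ball $o\subset\dc^-$ around $x_i$ with $S\in\A(o)'$, and write
$v=V_oA$ with $A\in\A(\dc^+)'\subseteq L'$. Then
$\pi_{x_i}(S)^*vS=V_oS^*AS$ is localized in $\dc^-$, since
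$S^*L'S=\A(\dc^-)$. This remains true after multiplying by $\pi(C)^*$ on the
left and by $C$ on the right, because $y^r(\dc^-)$ preserves $\A(\dc^-)$.
\end{proof}

Let $\Gamma$ be the free group on $s_1,s_2$. We obtain representations
$U,\tilde U$ of $\Gamma$ and an action $\ga\cdot v=\tilde U_\ga vU_\ga^*$ on
carriers, with
\begin{equation}\label{cov}
 U_\ga\,v^*v'\,U_\ga^*=(\ga\cdot v)^*(\ga\cdot v').
\end{equation}

\subsection{The algebra of the tree}

A \emph{site} is a pair $(\ga,j)\in\Gamma\times\{0,1,2,3\}$. A carrier
\emph{sits at} $(\ga,j)$ if it equals $\ga\cdot v$, with $v$ localized in
$a_j$ for $j\geq1$, and in the exterior for $j=0$. By Proposition \ref{ping}
and induction on the length, such a carrier is localized in $\dc_i^\pm$
when the reduced word $\ga$ begins with $s_i^{\pm1}$.

\begin{lemma}\label{comm}
Let $v_1,\dots,v_4$ sit at sites with $j\in\{0,1\}$. If neither of
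$v_1,v_2$ shares its site with one of $v_3,v_4$, then $v_1^*v_2$ commutes
with $v_3^*v_4$.
\end{lemma}
\begin{proof}
Call a pair of sites $(\ga,j),(\ga',j')$ a \emph{link} if
$\ga^{-1}\ga'\in\{1,s_1^{\pm1},s_2^{\pm1}\}$. Join the sites of $v_1,v_2$
by links through sites with $j=2$, and those of $v_3,v_4$ through sites with
$j=3$. It then suffices to prove the claim for two links without a common
site, with arbitrary $j$.

Each link lies over a vertex or an edge of the Cayley tree. Unless they lie
over the same edge, there is a vertex such that no branch at that vertex
contains a vertex of both. By (\ref{cov}) we may take it to be $1$, and
Lemma \ref{geo} applies.

In the remaining case we may assume that the two unitaries are
$v_1^*(s_i\cdot v_2)$ and $v_3^*(s_i\cdot v_4)$. Here all the $v_l$ sit over
$1$, with $v_1,v_3$ at different sites and $v_2,v_4$ at different sites.
Choose separated balls $o,o'\subset\dc_i^-$ so close to $x_i$ that
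$\pi_{x_i}(S_i)=V_oS_iV_o^*=V_{o'}S_iV_{o'}^*$. Write the unitaries as
\[
 v_1^*V_o\cdot V_o^*(s_i\cdot v_2),\qquad
 v_3^*V_{o'}\cdot V_{o'}^*(s_i\cdot v_4).
\]
By Lemma \ref{geo}, the first factor of either product commutes with both
factors of the other. The second factors are $S_iV_o^*v_2S_i^*$ and
$S_iV_{o'}^*v_4S_i^*$, and they commute by the same lemma.
\end{proof}

For $\Lambda\subseteq\Gamma$ let $\N(\Lambda)$ be the von Neumann algebra
generated by the $v_1^*v_2$ with $v_1,v_2$ sitting in $\Lambda\times\{1\}$.
Disjoint sets give commuting algebras. Put $\N=\N(\Gamma)$, so that
$\A(a_1)\subseteq\N\subseteq\A(D)$. The automorphisms
$\alpha_\ga=\Ad U_\ga$ of $\N$ map $\N(\Lambda)$ onto $\N(\ga\Lambda)$ and
preserve $\omega=\langle\eta,\cdot\,\eta\rangle$. From now on
\[
 v=V_{a_1},\qquad \rho=\rho_v\in\Delta_x,\qquad \eps=\eps(\rho,\rho),\qquad
 u_\ga=v^*(\ga\cdot v)\in\N .
\]
Since $u_\ga U_\ga=v^*\tilde U_\ga v$, the automorphisms
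$\beta_\ga=\Ad u_\ga\circ\alpha_\ga$ form a second action of $\Gamma$ on
$\N$. Define
\[
 \Dc(\rho^n,\rho^m)=\{t\in\N\ |\ t\rho^n(A)=\rho^m(A)t,\ A\in\N\},
 \qquad n,m\geq0 .
\]
This space contains $(\rho^n,\rho^m)$, and $Z=\Dc(\iota,\iota)$ is the
centre of $\N$.

\begin{lemma}\label{tree}
(a) $\rho(A)=u_\ga Au_\ga^*$ for $A\in\N(\Lambda)$ and $\ga\notin\Lambda$.
In particular $\rho(\N)\subseteq\N$.\\
(b) $\rho(t)\,\eps(\rho^n,\rho)=\eps(\rho^m,\rho)\,t$ for
$t\in\Dc(\rho^n,\rho^m)$. Thus $\Dc$ is a symmetric tensor category, and
$\rho$ is the identity on $Z$.
\end{lemma}
\begin{proof}
(a) We have $\pi_x(A)=V_{a_0}AV_{a_0}^*$, and $V_{a_0}^*(\ga\cdot v)$
commutes with $A$ by Lemma \ref{comm}.

(b) If $a\subset\tilde a$ and $a\perp a_1$, then $\A(a)$ commutes with $\N$
and is fixed by $\rho$. By (A2), $t$ intertwines $\rho^n$ and $\rho^m$ on
all of $\A(\tilde a)$. This algebra contains $u=v^*V_{a_2}$, and
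$\eps(\rho^n,\rho)=u\rho^n(u^*)$. By Lemma \ref{geo}, $V_{a_2}^*V_{a_0}$
commutes with $\N$, so $\rho(t)=utu^*$. Hence
$\rho(t)\eps(\rho^n,\rho)=ut\rho^n(u^*)=u\rho^m(u^*)t$.
\end{proof}

The next lemma is the place where the puncture is essential.

\begin{lemma}\label{inv}
There are normal states $\omega_n$ of $\N$ with $\omega_n\circ\rho=\omega$
and $\|\omega_n\circ\beta_\ga-\omega_n\|\to0$ for all $\ga\in\Gamma$.
\end{lemma}
\begin{proof}
Put $T_n=v^*V_{B_n}$ and let $\omega_n$ be the state of $T_n\eta$. Then
$\omega_n\circ\rho=\omega$, since $\rho=\Ad T_n$ on $\N$. Fix $s=s_i$ and
$S=S_i$. As $U_i\eta=\eta$, the state $\omega_n\circ\beta_s^{-1}$ is induced
by $v^*(s\cdot V_{B_n})\eta$.

By (A4) there is a carrier $y$, localized outside $D$, such that
$\la=\rho_y\in\Delta_{x_i}$ absorbs outside $\tilde D$. Let
\[
 F=S\la(S)^*=(s\cdot y)^*y .
\]
By Lemma \ref{comm}, $F\in\N'$. Absorption gives
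$\pi_{x_i}(\la(S))V_{B_n}=V_{B_n}\la(S)$, whence
$\pi_{x_i}(F)V_{B_n}F^*=s\cdot V_{B_n}$. For a small ball $o$ around $x_i$,
the unitary $v^*V_o$ commutes with $F$ by Lemma \ref{geo}, so
$\pi_{x_i}(F)=vFv^*$. Thus $v^*(s\cdot V_{B_n})=FT_nF^*$, and
$\omega_n\circ\beta_s^{-1}$ is induced by $T_nF^*\eta$.

Write $F^*=F_1F_2$ with $F_1=y^*V_{a_0}\in\A(D)'$ and
$F_2=V_{a_0}^*(s\cdot y)$. The unitary $F_2$ commutes with $\N$ by Lemma
\ref{comm}, and with $T_n$ by Lemma \ref{geo}. By (A1) and Kaplansky's
theorem, $F_1$ is a strong limit of unitaries $F_1'$ of the
$\mathrm{C}^*$-algebra generated by the $\A(a)$ with $a\in\K_x$, $a\perp D$.
Each $F_1'$ lies in $\N'$, and $\|[F_1',T_n]\|\to0$ by (\ref{loc}). Hence
\[
 \limsup_n\|T_nF^*\eta-F_1'F_2T_n\eta\|\leq\|(F_1-F_1')F_2\eta\|.
\]
The right side can be made arbitrarily small, and $F_1'F_2T_n\eta$ induces
$\omega_n$.
\end{proof}

\subsection{A normal left inverse}

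\begin{teo}\label{left}
There is a nonzero normal completely positive map $\Phi:\N\to\N$ such that
$\Phi(\rho(A)B\rho(C))=A\Phi(B)C$ for $A,B,C\in\N$.
\end{teo}
\begin{proof}
Represent $\N$ in standard form \cite{Haa}, with conjugation $J$. Let
$\Omega$ be the vector of the positive cone inducing $\omega$, and $\Pi$ the
canonical unitary implementation of $\beta$. Let $\N_0$ be the union of the
$\N(\Lambda)$ for finite $\Lambda$, and $\mathcal{V}$ the linear span of
$\N_0J\N_0J\Omega$. The closure of $\mathcal{V}$ is the range of the central
support $e$ of $\omega$, and it is $\Pi$-invariant. We have
$\omega_n(e)=\omega_n(\rho(e))=1$. By Lemma \ref{inv} and the
Powers--St{\o}rmer inequality, the vectors of the cone inducing the
$\omega_n$ are almost invariant unit vectors in $\overline{\mathcal{V}}$. As
$\Gamma$ is not amenable, the restriction of $\Pi$ to
$\overline{\mathcal{V}}$ is not contained in a multiple of the regular
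representation.

For $f=AJBJ$ with $A,B\in\N_0$, consider the densely defined intertwiner
\[
 \ell^2(\Gamma)\supset\mathbb{C}\Gamma\ni c\longmapsto
 \sum_\ga c(\ga)\Pi(\ga)f\Omega .
\]
If it is closable, polar decomposition embeds the cyclic representation of
$f\Omega$ in the regular one. So for some $f$ it is \emph{not} closable.
Choose a finite $\Lambda\ni1$ with $A,B\in\N(\Lambda)$, and put
\[
 f_\ga=u_\ga\alpha_\ga(A)\,Ju_\ga\alpha_\ga(B)J,
\]
so that $f_\ga\Omega=\Pi(\ga)f\Omega$. There are $c_n\in\mathbb{C}\Gamma$
such that the operators $X_n=\sum_\ga c_n(\ga)f_\ga$ satisfy
\[
 \|c_n\|_2\to0,\qquad X_n\Omega\to\Xi\neq0 .
\]
Deleting the values of $c_n$ on a slowly growing finite set, we may assume
that its support eventually avoids any given finite set. By Lemma
\ref{tree}a, for $A_1,A_2\in\N_0$ and $n$ large,
\begin{equation}\label{int}
 X_n\,A_1JA_2J=\rho(A_1)J\rho(A_2)J\,X_n .
\end{equation}
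So $X_n$ converges pointwise on $\mathcal{V}$ to an operator $X\neq0$ which
satisfies (\ref{int}).

We claim that $X$ is closable. Let $s=s_1$ and $\hat u=u_sJu_sJ$. The
operator $f_\ga$ is built from $\N(\{1\}\cup\ga\Lambda)$, and
$\hat u^*f_{\ga'}$ from $\N(\{s\}\cup\ga'\Lambda)$. If $\ga\Lambda$,
$\ga'\Lambda$ and $\{1,s\}$ are disjoint, it follows that
$f_\ga f_{\ga'}^*=f_{\ga'}^*\hat uf_\ga\hat u^*$. For large $n$, the only
exceptions in the support of $c_n$ have
$\ga^{-1}\ga'\in\Lambda\Lambda^{-1}$. Hence, for $\xi\in\mathcal{V}$,
\[
 \|X_n^*\xi\|^2\leq\|X_n\xi\|\,\|X_n\hat u^*\xi\|
 +2|\Lambda|^2\|f\|^2\|c_n\|_2^2\|\xi\|^2 .
\]
This is bounded in $n$. So $\mathcal{V}$ lies in the domain of $X^*$, which
proves the claim.

Let $R\neq0$ be the partial isometry in the polar decomposition of the
closure of $X$, extended by zero on $\mathcal{V}^\perp$. It satisfies
(\ref{int}), by normality for all $A_1,A_2\in\N$. For $C\in\N$ the operator
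$\Phi(C)=R^*CR$ therefore commutes with $J\N J$, so it lies in $\N$. The map
$\Phi$ has the stated properties.
\end{proof}

\section{The gauge group and the field net}

We first work in $\Delta=\Delta_x$, where we construct the Hilbert spaces and
the group. We then return to the whole spacetime.

\subsection{Local theory}\label{Loc}

\subsubsection{A classical charged field}

The first half of the next proof adapts the classification of statistics in
\cite{DHR}.

\begin{lemma}\label{W}
$\Dc(\iota,\rho)\neq0$.
\end{lemma}
\begin{proof}
The map $\Phi$ sends $\Dc(\rho^{n+1},\rho^{m+1})$ into $\Dc(\rho^n,\rho^m)$.
The selfadjoint arrow $d=\Phi(\eps)$ is nonzero, for otherwise Lemma
\ref{ND}a and normality would give $\Phi(1)=0$. Choose $\kappa=\pm1$ and
$\delta>0$ such that the spectral projection $e$ of $\kappa d$ for
$[\delta,\infty)$ is nonzero. Put
\[
 h=|d|^{-1/2}e,\qquad \Psi=\Phi(h\,\cdot\,h),\qquad N=\Psi(1)\in Z .
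\]
Naturality gives $h\eps h=\rho(h)\eps\rho(h)$, so $\Psi(\eps)=\kappa e$.

Let the symmetric group act on $e^{\otimes n}$ through $\kappa\eps$, and let
$P_n\leq e^{\otimes n}$ be the antisymmetrizer, with $P_0=1$. From
$(n+1)P_{n+1}=\rho(P_n)(e-n\kappa\,e\eps e)\rho(P_n)$ we get
\[
 (n+1)\Psi(P_{n+1})=(N-n)P_n .
\]
By positivity, $P_n=0$ for $n>\|N\|$. Let $n\geq1$ be the largest integer
with $P=P_n\neq0$, and put $\si=\rho^n$. Then $NP=nP$ and
$\Psi^n(P)=\binom{N}{n}$, so
\begin{equation}\label{one}
 \Psi^n(P)P=P .
\end{equation}
As $P_{n+1}=0$, only Young diagrams with at most $n$ rows occur in
$e^{\otimes2n}$. By Pieri's rule only one of these contains the product of
two sign representations of degree $n$, and it does so once. Hence
$\eps_\si$ acts as a sign on $P\otimes P=P\si(P)$.

There is $T\in(\si,\si^2)$ with $t=PTP\neq0$. Otherwise
\[
 P\,\si(S^*)\eps_\si\si(T)\,\si(P)=\si(S^*)\eps_\si\si(PTP)=0
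\]
for all $S,T\in(\si,\si^2)$. Since $\si$ is regular, Lemma \ref{ND}b would
give $P\si(P)=0$, and applying $\Psi^n$ would contradict (\ref{one}).

The operator $P\si(t)$ is supported by $P\si(P)$ on both sides. By
naturality,
\[
 P\si(t)=\eps_\si P\si(t)\eps_\si=\si(\eps_\si)\,t\,\si(P).
\]
Applying $\Psi^n$ and (\ref{one}) gives $t=\eps_\si\Psi^n(t)P$. So
$\Psi^n(t)\in\Dc(\iota,\si)$ is nonzero. Finally, $\si$ and $\rho$ are
equivalent.
\end{proof}

The next step removes the centre of $\N$. The disintegration is of the kind
used for split nets in \cite{KLM}.

\begin{lemma}\label{w}
There are $\mu\in\Delta$ and an isometry $w\in(\mu,\mu\rho)$ such that
\begin{equation}\label{rel}
 \mu(\eps)w^2=w^2,\qquad w^*\mu(\eps)w=ww^*,
\end{equation}
and $w^{*m}\mu(t)w^n$ is a scalar for all $t\in(\rho^n,\rho^m)$.
\end{lemma}
\begin{proof}
Let $\la=\rho_y\in\Delta$ absorb outside $B_1$. By (\ref{abs}), each
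$t\in\Dc(\rho^n,\rho^m)$ lies in $(\la,\la)=(\rho^n\la,\rho^m\la)$. Define
\[
 \theta(t)=\eps(\rho^m,\la)\,t\,\eps(\la,\rho^n)\in(\la\rho^n,\la\rho^m).
\]
This is a $*$-functor. It is the identity on $Z$ and equals $\la$ on the
arrows of $\Delta$. Computing $\rho(t)$ by naturality, once in $\Delta$ and
once in $\Dc$, gives $t=\rho^m(\eps(\la,\rho))\,t\,\rho^n(\eps(\rho,\la))$.
This says that $\theta(t\otimes1_\rho)=\theta(t)$.

Take $0\neq W\in\Dc(\iota,\rho)$. From $\eps W=\rho(W)$ we get
$\eps W^2=W^2$ and $W^*\eps W=WW^*$. So $\theta(W)$ satisfies (\ref{rel})
with $\la$ in place of $\mu$. Moreover it commutes with $Z$, and
$\theta(W)^{*m}\la(t)\theta(W)^n=W^{*m}tW^n\in Z$ for $t\in(\rho^n,\rho^m)$.

Since $(\la,\la)\cong(r,r)$, the abelian algebra $yZy^*$ commutes with the
representation $\Ad V_\dc$ of $\A(\dc)'$ for \emph{every} diamond $\dc$.
Decompose $\Hil_r=\int^\oplus\Hil_\zeta$ over it. By (A3) this
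representation extends normally to a type I factor contained in some
$\A(\dc_1)'$, and the factor can be chosen so that $\A(\dc)'$ has infinite
relative commutant in it. So the representation is a direct integral of
normal representations with infinite commutant. These have the form
$\Ad V_\dc^\zeta$ with $V_\dc^\zeta$ unitary.

Let $\dc$ range over a countable basis of diamonds. For almost every $\zeta$
these representations are compatible with inclusions, so the $V_\dc^\zeta$
define a path-independent cocycle on the basis. It extends to $\K$ by
\cite[Thm.~2.12, Lemma~2.22]{Ruz}. Thus $\la\cong\int^\oplus\la_\zeta$, with
almost every $\la_\zeta$ equivalent to an object of $\Delta$. The operator
$\theta(W)$ decomposes accordingly. For almost every $\zeta$ its component
intertwines $\la_\zeta$ with $\la_\zeta\rho$ and has the other required
properties, because by normality it suffices to test them on countably many
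operators. Choose such a $\zeta$ with nonzero component $w$. As $w^*w$ is a
scalar, we can normalize $w$.
\end{proof}

\subsubsection{The embedding functor}

\begin{prop}\label{functor}
There is a faithful, normal, symmetric tensor $*$-functor $H$ from $\Delta$
to separable $\mathbb{Z}_2$-graded Hilbert spaces. Moreover there are a
regular $\nu\in\Delta$ and linear maps $\psi:H(\si)\to(\nu,\nu\si)$ such that
\begin{equation}\label{psi}
\begin{aligned}
 \psi(\xi)^*\psi(\xi')&=\langle\xi,\xi'\rangle, &\quad
 \textstyle\sum_i\psi(\xi_i)\psi(\xi_i)^*&=1,\\
 \nu(t)\psi(\xi)&=\psi(H(t)\xi), &\quad
 \psi(\xi)\psi(\xi')&=\psi(\xi\otimes\xi'),
\end{aligned}
\end{equation}
where $\{\xi_i\}$ is an orthonormal basis.
\end{prop}
\begin{proof}
\emph{Adjoining $w$.} For $\si,\tau\in\Delta$ let
$\Ec(\si,\tau)\subseteq(\mu\si,\mu\tau)$ be the closed span of the operators
$w^{*m}\mu(t)w^n$ with $t\in(\rho^n\si,\rho^m\tau)$. These spaces are closed
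under products, by (\ref{rel}) and $w\mu(t)=\mu(\rho(t))w$. For
$A\in\Ec(\si,\si')$ put
\[
 A\otimes1_\tau=A,\qquad
 1_\tau\otimes A=\mu(\eps(\si',\tau))\,A\,\mu(\eps(\tau,\si)).
\]
The interchange law $(A\otimes1)(1\otimes B)=(1\otimes B)(A\otimes1)$ holds
when one of the arrows has the form $\mu(t)$, because the other is an
intertwiner. For $A,B\in\{w,w^*\}$ it is (\ref{rel}). It is preserved, in
each variable, by composition, tensoring with identities, linear
combinations and limits. So $\Ec$ is a symmetric tensor category with
$\Ec(\iota,\iota)=\mathbb{C}$, and its tensor product is normal in each
variable. We regard $\Delta$ as a subcategory through the faithful normal
functor $\mu$, and we add the projections of $\Ec$ as subobjects.

\emph{Subobjects with conjugates.} Let $e\in\Ec(\si,\si)$ be a nonzero
projection. There is $T\in(\rho,\si\rho)$ with
\[
 R=(e\otimes1_\rho)\,T\,w\neq0\quad\text{in }\Ec(\iota,\si\rho).
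\]
Otherwise, multiplying the arrows of Lemma \ref{ND}b by $e\otimes1_\rho$ on
the left and by $1_\si\otimes w$ on the right, we would get $e\otimes w=0$.
Put $\bar R=\eps(\si,\rho)R$ and
\[
 d=(1_\si\otimes\bar R^*)(R\otimes1_\si),\qquad
 d'=(1_\rho\otimes R^*)(\bar R\otimes1_\rho).
\]
Consider the normal map
$\phi(A)=(\bar R^*\otimes1)(1_\rho\otimes A)(\bar R\otimes1)$. By naturality
$d=\phi(\eps_\si)$, so $d$ is selfadjoint, and likewise $d'$. Also $d\neq0$:
if not, $\phi$ would vanish on the arrows of Lemma \ref{ND}b, hence on the
identity, forcing $R=0$.

Both $(d\otimes1)R$ and $(1\otimes d')R$ equal
$(1\otimes\bar R^*\otimes1)(R\otimes R)$. The same equality then holds for
bounded Borel functions of $d$ and $d'$. Let $f,f'$ be the spectral
projections of $|d|,|d'|$ for $[\delta,\infty)$, with $\delta>0$ so small
that $f\neq0$. Then $f\leq e$, and
\[
 (f\otimes f')R,\qquad (f'\otimes d^{-1}f)\bar R
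\]
solve the conjugate equations for $f$ and $f'$. By exhaustion, every object
of $\Ec$ is a countable direct sum of objects with conjugates.

\emph{The functor.} The Doplicher--Roberts theorem \cite{DR1,HM} states that
a symmetric tensor $\mathrm{C}^*$-category with conjugates, subobjects,
direct sums and irreducible unit is equivalent to the finite dimensional
part of $\Rep(G_0,k_0)$, for a compact group $G_0$. We apply it to the
objects of $\Ec$ with conjugates. The equivalence extends by direct sums to
a full, faithful, normal, symmetric tensor functor
$H:\Ec\to\Rep(G_0,k_0)$. Restricting to $\Delta$ and keeping only the grading
gives the required functor.

Every $\si$ embeds in $\si\rho\cong\rho$ through $1_\si\otimes w$. So
$H(\rho)$ contains each irreducible representation of $G_0$, with infinite
multiplicity, and we may identify it with $L^2(G_0,\ell^2)$. For
$\xi\in H(\si)$ let $\psi(\xi)\in\Ec(\rho,\rho\si)$ correspond to the
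intertwiner
\begin{equation}\label{fell}
 f\longmapsto\big(g\mapsto f(g)\otimes g\xi\big).
\end{equation}
With $\nu=\mu\rho$ we have $\psi(\xi)\in(\nu,\nu\si)$, and (\ref{psi}) is
read off from (\ref{fell}).
\end{proof}

The group $G_0$ should be thought of as the stabilizer of the classical
field $w$. It plays no further role.

\subsubsection{The group}

Let $G$ be the group of unitary monoidal natural automorphisms $g=(g_\si)$
of $H$ on $\Delta$, with the topology of pointwise strong convergence. Let
$k\in G$ be the grading. The proof of local compactness below follows the
pattern known for commutative multiplicative unitaries \cite{BaS}.

\begin{teo}\label{group}
The group $G$ is second countable and locally compact, and $k$ is central.
The functor $H:\Delta\to\Rep(G,k)$ is full and faithful, and $H(\rho)$ is an
infinite multiple of the regular representation.
\end{teo}
\begin{proof}
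\emph{$G$ is Polish.} Let $g$ be a unitary on $H(\rho)$ such that
\begin{equation}\label{g}
 g^{\otimes m}H(t)=H(t)g^{\otimes n},\qquad t\in(\rho^n,\rho^m),\quad
 n,m\geq1 .
\end{equation}
Transport by unitary arrows defines $g$ on all regular objects, naturally
and multiplicatively. For any $\si$ put $h=g_{\si\rho}(1\otimes g^*)$. Then
$h\otimes1=g_{\si\rho\rho}(1\otimes g^*\otimes g^*)$ commutes with the graded
flip of the last two factors and with all operators on the last factor.
These generate all operators on the last two factors. So $h=g_\si\otimes1$
for a unitary $g_\si$, which depends continuously on $g$. Tensoring with
$\rho$ shows that $(g_\si)\in G$. Hence $G$ is the closed subgroup of the
unitary group of $H(\rho)$ defined by (\ref{g}).

\emph{A measure on $G$.} The $\psi(\xi)$ are arrows of $\Delta$, so we may
apply $H$ to them. By (\ref{psi}) the formula
\[
 Y_\si(\zeta\otimes\xi)=H(\psi(\xi))\zeta
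\]
defines unitaries on $H(\nu)\otimes H(\si)$. They are natural in $\si$, and
$Y_{\si\tau}=(Y_\si)_{12}(Y_\tau)_{13}$. Write $Y=Y_\rho$, and let $y_{ij}$
be its matrix entries in a homogeneous basis, with degrees $|i|$. Let
$\Sigma$ be the diagonal operator $(-1)^{|i||j|}$ on
$H(\rho)\otimes H(\rho)$. Naturality with respect to $\eps$ gives the first
of the relations
\[
 \Sigma_{23}Y_{12}Y_{13}=Y_{13}Y_{12}\Sigma_{23},\qquad
 Y_{13}^*\Sigma_{23}Y_{12}=Y_{12}\Sigma_{23}Y_{13}^*,
\]
and the second follows from it. One entry of the second reads
$(-1)^{|i|}y_{ij}^*y_{ij}=(-1)^{|j|}y_{ij}y_{ij}^*$, so $y_{ij}=0$ unless
$|i|=|j|$. The signs then cancel, and the $y_{ij}$ generate an abelian von
Neumann algebra. The same computation with scalar entries shows that every
element of $G$ is even, so $k$ is central.

Thus $Y$ is a measurable function with values in the unitary group of
$H(\rho)$. By naturality and separability its values satisfy (\ref{g})
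almost everywhere. So there is a projection valued measure $E$ on $G$,
acting on $H(\nu)$, such that
\begin{equation}\label{E}
 Y_\si=\int_G dE(g)\otimes g_\si .
\end{equation}
This holds first for regular $\si$, and then for all $\si$ by considering
$\si\rho$.

Each $h\in G$ intertwines the $H(\psi(\xi))$, that is
$(h_\nu\otimes h_\rho)Y=Y(h_\nu\otimes1)$. Therefore
$h_\nu E(X)h_\nu^*=E(hX)$ for Borel sets $X$, and the null sets of $E$ are
invariant under left translations. The Mackey--Weil theorem
\cite[Thm.~7.1]{Mac} states that a Polish group with a nonzero, finite,
quasi-invariant Borel measure is locally compact. So $G$ is locally compact.
By the imprimitivity theorem $H(\nu)$ is a multiple of the regular
representation. Since $\nu$ is regular, the multiplicity may be taken
infinite.

\emph{Fullness.} Let $T:H(\si)\to H(\tau)$ commute with $G$. By (\ref{E}) the
arrow $\sum_i\psi(T\xi_i)\psi(\xi_i)^*\in(\nu\si,\nu\tau)$ has image
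$Y_\tau(1\otimes T)Y_\si^*=1\otimes T$. As $T$ is even, it follows that for
every regular $\la$ there is a unique $t_\la\in(\si\la,\tau\la)$ with
$H(t_\la)=T\otimes1$. Let $\la$ be localized in a diamond of $\K_x$ inside
$B_n$. Then $\rho\la=\la\rho$, so $t_\rho=t_{\rho\la}=t_\la$ as operators.
Since $\la$ is the identity on $\A(B_n)'$, the operator $t_\rho$ intertwines
$\si$ and $\tau$ there. This holds for all $n$. So $t_\rho\in(\si,\tau)$, and
as such its image is $T$.
\end{proof}

\subsection{Global theory}\label{Glob}

\subsubsection{The field net}

We now regard $H$ as a functor on $\Zut$. Choose a subobject $r_0$ of $r$
with $H(r_0)=L^2(G)$, the left regular representation. In this section
$V_a$, $\pi_x$ and $\pi$ refer to $r_0$, and $\Hil=\Hil_{r_0}$. An arrow
$t\in(r_0,r_0)$ acts on $\Hil$ as $V_at_aV_a^*$, independently of $a$. In
this way the right regular representation becomes a continuous
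representation $U$ of $G$ on $\Hil$, which generates $(r_0,r_0)$. For
$\xi\in H(z)$, formula (\ref{fell}), now on $G$, defines an arrow
$m(\xi)\in(r_0,r_0\otimes z)$. Put
\[
 \psi_a(\xi)=V_a\,m(\xi)_a\,V_a^*,\qquad a\in\K ,
\]
and let $\F(a)$ be the von Neumann algebra generated by $\pi(\A(a))$ and all
the $\psi_a(\xi)$.

\begin{teo}\label{field}
The correspondence $a\mapsto\F(a)$ is an isotonous net, stable under
$\Ad U$, with the following properties.\\
(a) For each $z$, $\psi_a(H(z))$ is a Hilbert space of isometries with
support $1$. It transforms as $H(z)$ and implements $y^z(a)$.\\
(b) Causally disjoint algebras obey normal commutation relations for the
grading $U(k)$.\\
(c) The net is irreducible, and $\bigcap_{a\ni x}\F(a)=\mathbb{C}1$ for all
$x\in\M$.\\
(d) $\F(a)^G=\pi(\A(a))$.\\
(e) If $\dc_1\Subset\dc$, there is a $G$-stable type I factor between
$\bigvee_{a\perp\dc}\F(a)$ and $\bigvee_{a\perp\dc_1}\F(a)$.
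\end{teo}
\begin{proof}
(a) By (\ref{fell}), the $\psi_a$ satisfy (\ref{psi}) with $\pi(t_a)$ in
place of $\nu(t)$, and $U(g)\psi_a(\xi)U(g)^*=\psi_a(g\xi)$. That $m(\xi)$ is
an arrow gives
\begin{equation}\label{transp}
 \psi_{\partial_0b}(\xi)=\pi(z(b))\psi_{\partial_1b}(\xi),\qquad
 \psi_a(\xi)\pi_x(A)=\pi_x(y^z(a)(A))\psi_a(\xi),
\end{equation}
for 1-simplices $b$, $a\in\K_x$ and $A\in\Ax_x$. The first relation implies
isotony.

(b) Let $a\perp a'$. By (A2) and (\ref{transp}), $\F(a)$ is generated by the
algebras of diamonds which lie together with $a'$ in some $\K_x$. So we may
assume $a,a'\in\K_x$. Then (\ref{transp}) shows that the observables of
either diamond commute with the fields of the other. Let $\xi\in H(z)$ and
$\xi'\in H(z')$ be homogeneous, and let $u=z'(p)$ for a path $p$ in $\K_x$
from $a$ to $a'$. Since $y^z(a)(u)=u\,\eps(z,z')_a$,
\[
 \psi_a(\xi)\psi_{a'}(\xi')
 =\pi_x(u\,\eps(z,z')_a)\psi_a(\xi\otimes\xi')
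 =\pm\psi_{a'}(\xi')\psi_a(\xi),
\]
with the minus sign when both vectors are odd. The relation with
$\psi_a(\xi)^*$ follows on inserting $\sum_i\psi_a(\xi_i)\psi_a(\xi_i)^*=1$.

(c) The commutant of the $\pi(\A(a))$, $a\in\K_x$, is $(r_0,r_0)=U(G)''$. If
$t\in(r_0,r_0)$ also commutes with the $\psi_a(\xi)$, then $H(t)$ commutes
with left translations and with multiplication by matrix coefficients, so it
is a scalar. Thus the $\F(a)$, $a\in\K_x$, are already irreducible. An
element of $\bigcap_{a\ni x}\F(a)$ lies in $U(G)''$ by (b), so it is even. By
(b) again it commutes with these $\F(a)$.

(d) The operator $V_\dc\eps(r_0,r_0)_\dc V_\dc^*$ has the form
$\sum\psi_\dc(\xi_i)t_{ij}\psi_\dc(\xi_j)^*$ with $t_{ij}\in U(G)''$. Lemma
\ref{ND}a, applied to $y^{r_0}(\dc)$, therefore gives
\[
 V_\dc\A(\dc)V_\dc^*\subseteq\F(\dc)\vee U(G)'' .
\]
Let $B\in\F(a)^G$ and $\dc\perp a$. By (b) and this inclusion,
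$A=V_\dc^*BV_\dc$ commutes with $\A(\dc)$. By (\ref{loc}) and the
connectedness of the causal complement of $a$, the operator $A$ does not
depend on $\dc$. So $A\in\A(a)$ by Haag duality, and $B=\pi(A)$.

(e) Fix $x\in\dc_1$. To $\si=\Ad u\circ y^z(a)\in\Delta_x$ we attach the
Hilbert space of isometries $\mathcal{L}_\si=\pi_x(u)\psi_a(H(z))$. By (a) it
depends only on $\si$, and
$\mathcal{L}_\si\mathcal{L}_\tau\subseteq\mathcal{L}_{\si\tau}$. Let $\la$ be
as in (A4). The closed span of $\mathcal{L}_\la\mathcal{L}_\la^*$ is a
$G$-stable type I factor contained in $\bigvee_{a\perp\dc_1}\F(a)$. If $\si$
is localized outside $\dc$, then
$\mathcal{L}_\si\mathcal{L}_\la\subseteq\mathcal{L}_\la$, so this factor
contains $\mathcal{L}_\si$.
\end{proof}

\subsubsection{Completeness, amenability and uniqueness}

\begin{proof}[Proof of Theorem \ref{main}]
In view of Theorems \ref{group} and \ref{field}, three points remain. We use
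the normal, unital, $G$-equivariant embeddings
\[
 j_a:\mathfrak{B}(H(r))\to\F(a),\qquad
 j_a(T)=\sum_i\psi_a(T\xi_i)\psi_a(\xi_i)^* .
\]

\emph{Every representation occurs.} Let $L\in\Rep(G,k)$. By Fell's
absorption principle there is a unitary intertwiner
$T:L\otimes H(r)\to H(r)$. The operators $\chi_a(\xi)=j_a(T(\xi\otimes\cdot))$
form a Hilbert space of isometries in $\F(a)$, with support $1$, which
transforms as $L$. By Theorem \ref{field}d,
\[
 \pi(z(b))=\sum_i\chi_{\partial_0b}(\xi_i)\chi_{\partial_1b}(\xi_i)^*
\]
defines a 1-cocycle $z$. It is path-independent on each $\K_x$, because
$\pi_x$ is faithful. Hence $z\in\Zut$ by \cite[Prop.~3.12]{Ruz}. For
$\xi'\in H(z)$, the operator $\psi_a(\xi')^*\chi_a(\xi)$ is independent of
$a$ by (\ref{transp}), so it is a scalar by Theorem \ref{field}c. The two
Hilbert spaces of isometries therefore coincide, and $H(z)\cong L$.

\emph{Amenability.} Let $\varphi$ be a vector state on $\Hil$, and let
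$g\in G$. The normal functional $\varphi\circ\Ad U(g)-\varphi$ vanishes on
$\bigcap_n\F(B_n)=\mathbb{C}1$. By weak compactness of the unit ball, its
norm on $\F(B_n)$ tends to zero. Restrict the states $\varphi\circ j_{B_n}$
to $L^\infty(G)\subset\mathfrak{B}(H(r))$. Any weak$^*$ limit point is an
invariant mean.

\emph{Uniqueness.} Let $H'$ be an equivalence of $\Delta$ with
$\Rep(G',k')$. It is normal, since it is an isomorphism on each
$(\si,\si)$. Applying $H'$ to the arrows (\ref{psi}) gives unitaries
$H'(\nu)\otimes H(\si)\to H'(\nu)\otimes H'(\si)$. The argument leading to
(\ref{E}) applies to them unchanged, and shows that their values are unitary
monoidal isomorphisms $H\to H'$ preserving the grading. By Tatsuuma's duality
theorem \cite{Tat}, the group of unitary monoidal automorphisms of $H'$ is
$G'$. So $(G,k)\cong(G',k')$.
\end{proof}

\section{Concluding remarks}

(1) Theorem \ref{main} extends the basic properties of charges to infinite
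statistics. Every sector has an antiparticle sector, given by the conjugate
representation. Every irreducible sector is of Bose or of Fermi type,
according to the value of $k$. The permutation group acts on its powers as
it does on the tensor powers of a Hilbert space, up to this sign. The Hilbert
space of the fields decomposes under the observables according to the
Plancherel measure of $G$.

\smallskip\noindent
(2) Amenability is a restriction with no counterpart in the compact theory.
It excludes $SL(2,\mathbb{R})$ and the nonabelian free groups as gauge groups
of a net satisfying (A1)--(A4). We do not know whether every amenable group
occurs. We expect that the $SO(2)$-invariant part of two copies of the net in
Appendix \ref{App} has the Euclidean group of the plane as gauge group, and
hence irreducible sectors with infinite statistics. We have not verified
(A1)--(A4) for that net.

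\smallskip\noindent
(3) We have not derived (A4) from the other assumptions, and we make no claim
about nets that violate it. Nor have we treated the cocycles that are not
path-independent, which carry representations of the fundamental group of
$\M$ \cite{Ruz,BR2}.

\appendix
\section{A net with a noncompact gauge group}\label{App}

\textbf{The model -} We consider the derivatives of the massless, minimally
coupled scalar field on $\M=\mathbb{R}\times S^3$. Let $\mathcal{S}$ be the
space of real solutions of $\Box f=0$ with Cauchy data in
$H^{1/2}\oplus H^{-1/2}$, on one and hence on every smooth spacelike Cauchy
surface. Let $Q(f)$ be the symplectic product of the constant solution $1$
with $f$. The space $\ker Q/\mathbb{R}1$ has a positive frequency complex
structure. Let $\Hil_o$ be its Fock space, with Weyl operators
$\mathrm{W}(f)$. Let $\mathcal{S}(\dc)$ be the closure of the set of solutions
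with smooth data compactly supported in the base of $\dc$. We define
$\A(\dc)$ to be generated by the $\mathrm{W}(f)$ with
$f\in\mathcal{S}(\dc)\cap\ker Q$.

\begin{prop}
This net satisfies (A1)--(A4), and its gauge group is not compact.
\end{prop}
\begin{proof}
\emph{(A1) and (A2).} The commutant of the Weyl operators of a real subspace
is generated by those of its symplectic complement \cite{Ara}. So the
commutant of the algebras of the diamonds in an open set $R$ is generated by
the $\mathrm{W}(f)$ with $df=0$ on $R$. Any compact acausal spacelike
hypersurface with boundary extends to a spacelike Cauchy surface \cite{BeS},
so the regions compared below can be based on one surface. We use three
standard facts on Sobolev spaces. No nonzero element of $H^{\pm1/2}$ is
supported on a smooth hypersurface. A step function with a jump across a
hypersurface is not in $H^{1/2}$. An element of $H^{\pm1/2}$ supported in the
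closure of a smooth domain is a limit of test functions on that domain. By
the first two, the condition $df=0$ extends across the boundary of a base
and across a puncture. This gives (A2) and the factor property, and with the
third it gives punctured duality. It also shows that $\A(\dc)$ is generated by
the $\A(a)$ with $a\subset\dc$, $a\in\K_x$, when $x\in\dc$. The factors are
infinite, as they contain Weyl pairs.

\emph{Sectors.} Fix $h\in\mathcal{S}$ and $h_a\in\mathcal{S}(a)$ with
$Q(h)=Q(h_a)=1$. For $q\in\mathbb{R}$ the unitaries
$V_a=\mathrm{W}(q(h_a-h))$ define an irreducible cocycle $z_q$. Let
$x\in\dc_1\Subset\dc_2\Subset\dc_3\Subset\dc$ and $a\perp\dc$. The
$\rho_q=y^{z_q}(a)$ form a group of automorphisms of $\Ax_x$ which multiply
Weyl operators by phases. Choose $\chi\in\mathcal{S}(\dc)\cap\ker Q$ equal to
$1$ on $\dc_3$. Then
\[
 \mathrm{W}(t\chi)\in\A(\dc)\cap\A(\dc_3)',\qquad
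 \rho_q(\mathrm{W}(t\chi))=e^{\pm iqt}\mathrm{W}(t\chi).
\]
Intertwiners of the $\rho_q$ lie in $\A(a)$ and so commute with
$\mathrm{W}(t\chi)$. Hence the $z_q$ are inequivalent. A compact second
countable group has only countably many irreducible representations, so it
remains to prove (A3) and (A4).

\emph{(A3).} Taking a Gaussian state for the zero mode gives a pure quasifree
Hadamard representation of the scalar field itself on
$L^2(\mathbb{R})\otimes\Hil_o$. The field net is split there \cite{Ver}. The
observables act by the direct integral of the sectors $z_q$, which is an
isomorphism on $\A(a')'$ for each $a'$. Taking $a'\subset\dc$,
$a'\perp\dc_1$, we see that $\A(\dc_1)$ and $\A(\dc)'$ generate their tensor
product, with infinite commutant. This gives (A3).

\emph{(A4).} By (A3) there are isometries $t_i\in\A(\dc_1)'$, with orthogonal
ranges summing to $1$, such that $\la_0=\sum_it_i(\cdot)t_i^*$ has range in
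$\A(\dc_2)$. Let $E$ be the spectral measure of $\mathrm{W}(\pm t\chi)$, with
the sign for which $\rho_q(E(X))=E(X+q)$. It has the Lebesgue measure class,
and by (A3) it generates a tensor product with $\A(\dc_2)$. So
\[
 \la(A)=\int\rho_q(\la_0(A))\,dE(q),\qquad A\in\Ax_x,
\]
is well defined. It is equivalent to an infinite multiple of the direct
integral of the $\rho_q$, which is the representation of a cocycle. It is the
identity on the $\A(a')$ with $a'\subset\dc_1$, $a'\in\K_x$, and these
generate $\A(\dc_1)$. Hence $\la$ belongs to $\Delta_x$ and is localized
outside $\dc_1$. By construction $\rho_q\la=\la$.

Let $x\in B\Subset\dc_1$. Then $\la(\A(B)')$ commutes with $\A(B)$, with
$\A(\dc)'$ and with the operators $\mathrm{W}(q(h_a-h_B))$. These generate the
commutant of the $\A(a')$ with $a'\subset\dc$, $a'\perp B$. Indeed, a
solution in $\ker Q$ which vanishes on that shell is the sum of a part inside
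$B$ and a part outside $\dc$, with opposite values of $Q$. So $\la(\A(B)')$
lies in the von Neumann algebra generated by those $\A(a')$. Every $\si$
localized outside $\dc$ is the identity on that algebra, whence $\si\la=\la$.
\end{proof}

\end{document}
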